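\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Large spaces with the scalar-plus-compact property]{Banach spaces of arbitrarily large density\\ with the scalar-plus-compact property}
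\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, Banach spaces of arbitrarily large density on which every bounded operator is a scalar multiple of the identity plus a compact operator. The densities obtained include $\aleph_1$, the continuum and every infinite $\kappa$ with $\kappa^{\aleph_0}=\kappa$.
\end{abstract}
\maketitle

\section*{Introduction}
J. Lindenstrauss \cite{Lin} asked for an infinite-dimensional Banach space with the \emph{scalar-plus-compact property}, that is, one on which every bounded operator has the form $\lambda I+S$ with $S$ compact. On the hereditarily indecomposable (HI) space of W.T. Gowers and B. Maurey \cite{GM} every operator has this form with $S$ strictly singular. However, G. Androulakis and Th. Schlumprecht \cite{AS} showed that $S$ need not be compact, and A. Manoussakis and A. Pelczar-Barwacz \cite{MP} found the same obstruction in a wide class of spaces built on mixed Tsirelson spaces. The question was answered by S.A. Argyros and R. Haydon \cite{AH}. Their method has since produced examples containing a given separable uniformly convex space \cite{AFH}, examples saturated with unconditional sequences \cite{MPS} and examples without reflexive subspaces \cite{AM}; see \cite{LS} for a recent account. To our knowledge, all examples in the literature are separable.

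For non-separable spaces several weaker forms of rigidity are known. S. Shelah and J. Stepr\=ans \cite{SS} constructed a non-separable space on which every operator is a scalar plus an operator with separable range, and H.M. Wark \cite{Wa} gave a reflexive one. S.A. Argyros and A. Tolias \cite{AT} obtained a non-separable HI space on which every operator is a scalar plus a weakly compact operator. An HI space has density at most the continuum $\mathfrak c$. Indecomposable spaces of arbitrarily large density were constructed by P. Koszmider, S. Shelah and M. \'Swi\c{e}tek \cite{KSS} under the generalized continuum hypothesis. Their spaces are of the form $C(K)$, so they contain $c_0$ and fail the scalar-plus-compact property.

We prove that non-separable spaces with the scalar-plus-compact property exist, and that there is no bound on their density. No additional set-theoretic axiom is used. More precisely, let $\kappa$ be one of the cardinals $\aleph_n$, or any infinite cardinal with $\kappa^{\aleph_0}=\kappa$. Theorem~\ref{main} gives $2^\kappa$ spaces of density $\kappa$ with the scalar-plus-compact property, such that every operator between two different ones is compact. They can be chosen to contain any given Schur space or asymptotic $\ell_1$ space of density at most $\kappa$, for instance any of the spaces of \cite{MP} defined by Schreier families. Our interest is in uncountable $\kappa$, and we claim no novelty for separable examples.

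The construction starts from the Argyros--Haydon space $\X$, whose properties we quote. We first embed $\X$ in a separable space $F$ with $F/\X=C(\{-1,1\}^\N)$. The space $F$ contains a distinguished copy $K$ of $\ell_1$. We then take an $\ell_1$-sum of $\kappa$ copies of $F$ and identify the basis vectors of each copy of $K$ with prescribed vectors of the sum. The main estimate shows that, whatever vectors are prescribed, every operator from $F$ to the resulting space $W$ is an $\ell_1$-combination of the canonical maps plus a compact operator. An operator $T$ on $W$ therefore induces an operator $\widehat T$ on $\ell_1(\kappa)$. Some of the identifications force $\widehat T$ to be a scalar $\lambda$. The others make every bounded sequence of $W$ come, up to a constant and a small perturbation, from a single copy of $F$. This forces $T-\lambda I$ to be compact.

Three of our tools have well-known ancestors. Gluing along operators of small norm is the method of J. Bourgain and G. Pisier \cite{BP}, carried over to non-separable spaces by J. Lopez-Abad \cite{LA}. The space $F$ is related to the twisted sums with strictly singular quotient map of \cite{CCKY}. The argument which makes $\widehat T$ scalar is an elementary form of S. Shelah's black box, as used for endomorphism rings in \cite{Sh,CG}.

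Section 1 fixes the terminology. In Section 2 we find countable families of operators on $\ell_1(\kappa)$ with trivial commutant. Section 3 collects what we need about $\X$. The space $F$ is defined in Section 4, and Section 5 contains the main estimate. The last section is devoted to the construction of the spaces and ends with two questions.

\section{Preliminaries}
Banach spaces are real and operators are bounded and linear. A contraction is an operator of norm at most one. An operator into $W$ is \emph{compact modulo} a closed subspace $Y$ if its composition with the quotient map $W\to W/Y$ is compact. We write $\ell_1(\Lambda,Z)$ for the $\ell_1$-sum of copies of $Z$ indexed by a set $\Lambda$, and $(e_\beta)$ for the unit vectors of $\ell_1(\Lambda)$. For $c\in\ell_1(\Lambda)$ and $z\in Z$ we put $c\otimes z=(c(\beta)z)_{\beta\in\Lambda}$.

\begin{definition}[cf.\ \cite{Me}]
A bounded sequence $(w_n)$ is \emph{uniformly weakly null} (u.w.n.) if
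$$
\lim_{N\to\infty}\frac1N\sup_{\#A=N}\Big\|\sum_{n\in A}w_n\Big\|=0 .
$$
A Banach space has \emph{property (S)} if all its u.w.n.\ sequences are norm null.
\end{definition}
The supremum is subadditive in $N$, so it suffices to check the limit along some sequence of values of $N$. A u.w.n.\ sequence is weakly null. The notion is preserved by operators, by passing to subsequences and by adding a norm null sequence.

Schur spaces have property (S). So does every space with an asymptotic $\ell_1$ basis. Indeed, a weakly null sequence which is not norm null has a subsequence close to a seminormalized block sequence $(x_n)$, and $\|\sum_{n=N+1}^{2N}x_n\|$ is then bounded below by a fixed multiple of $N$.

Throughout, $C=C(\{-1,1\}^\N)$, and $K\subset C$ is the closed span of the coordinate functions. These functions are isometrically equivalent to the unit vector basis of $\ell_1$.

\begin{lemma}\label{CK}
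Let $W$ not contain $c_0$ and let $S:C\to W$ be an operator. Then $S$ is weakly compact, and every bounded sequence in $C$ has a subsequence $(f_n)$ such that $(S(f_{2n}-f_{2n-1}))_n$ is u.w.n.
\end{lemma}
\begin{proof}
Weak compactness is Pe\l czy\'nski's theorem \cite{Pe}. Hence $S^*(B_{W^*})$ is a uniformly integrable subset of $L_1(\mu)$ for some probability measure $\mu$ (see \cite[Chapter 15]{DJT}). Truncating the densities, we get for every $\e>0$ a constant $L_\e$ with
$$
\|Sf\|\le L_\e\|f\|_{L_2(\mu)}+\e\|f\|_\infty,\qquad f\in C .
$$
Choose the subsequence weakly convergent in $L_2(\mu)$, and so that the differences $g_n=f_{2n}-f_{2n-1}$ satisfy $\sum_{n<m}|\langle g_n,g_m\rangle|\le1$. Then $\|\sum_{n\in A}g_n\|_{L_2(\mu)}=O(\sqrt{\#A})$, and the conclusion follows.
\end{proof}

\begin{definition}
An infinite cardinal $\kappa$ has the \emph{covering property} if there is a family of at most $\kappa$ countable subsets of $\kappa$ such that every countable subset of $\kappa$ is contained in one of them.
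\end{definition}
This holds for $\aleph_0$ and passes from $\kappa$ to $\kappa^+$, so it holds for each $\aleph_n$. It also holds whenever $\kappa^{\aleph_0}=\kappa$, for example if $\kappa=2^\lambda$ with $\lambda$ infinite. Conversely, the covering property gives $\kappa^{\aleph_0}\le\kappa\cdot\mathfrak c$. It therefore implies that $\kappa\le\mathfrak c$ or $\kappa^{\aleph_0}=\kappa$.

\section{Families of operators with trivial commutant}
\begin{proposition}\label{rigid}
Let $\Lambda$ be a set of infinite cardinality $\kappa$, where $\kappa\le\mathfrak c$ or $\kappa^{\aleph_0}=\kappa$. There is a countable family of contractions on $\ell_1(\Lambda)$ such that every operator commuting with all of them is a multiple of the identity.
\end{proposition}
\begin{proof}
If $\kappa\le\mathfrak c$, take $\Lambda\subset[0,1]$ and fix $\beta_0\in\Lambda$. An operator commuting with $e_\beta\mapsto\beta e_\beta$ is diagonal. If it also commutes with $e_\beta\mapsto e_{\beta_0}$, its diagonal entries are equal.

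Assume now that $\kappa^{\aleph_0}=\kappa$. Let $\mathcal B$ be the set of all sequences $\sigma=(\sigma(0),\sigma(1),\dots)$ in $\kappa$. We may take for $\Lambda$ the union of $\mathcal B$ and the set of finite sequences in $\kappa$. As $\ell_1(\Lambda)$ has cardinality $\kappa$, we can enumerate
$$
B_{\ell_1(\Lambda)}\times\ell_1(\Lambda)=\{(v_\alpha,y_\alpha):\alpha<\kappa\}.
$$
Let $\Pi$ be the coordinate projection onto $\ell_1(\mathcal B)$. For $n\ge1$ define a contraction $R_n$ by $R_ne_\sigma=e_{\sigma|n}$ for $\sigma\in\mathcal B$, where $\sigma|n=(\sigma(0),\dots,\sigma(n-1))$, and by $R_ne_s=0$ for finite sequences $s$. Any $c\in\ell_1(\mathcal B)$ is determined by $(R_nc)_n$, because $(R_nc)(\tau|n)\to c(\tau)$ for each $\tau\in\mathcal B$.

Call $\sigma\in\mathcal B$ \emph{active} if $y_{\sigma(0)}\notin\R v_{\sigma(0)}$ and there is $c_\sigma\in\ell_1(\mathcal B)$, necessarily unique, with $R_nc_\sigma=y_{\sigma(n)}$ for all $n\ge1$.

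\begin{claim}
There is a function $h:\mathcal B\to[0,1]$ such that for every active $\sigma$
\begin{equation}\label{neq}
h(\sigma)y_{\sigma(0)}\ne\sum_{\tau\in\mathcal B}c_\sigma(\tau)h(\tau)v_{\tau(0)} .
\end{equation}
\end{claim}
Say that $A\subset\mathcal B$ is closed if $\supp c_\sigma\subset A$ for each active $\sigma\in A$. By Zorn's lemma there is a maximal function $h:A\to[0,1]$ such that $A$ is closed and \eqref{neq} holds for all active $\sigma\in A$. Suppose $A\ne\mathcal B$. Supports are countable, so there is a non-empty countable set $A'$, disjoint from $A$, with $A\cup A'$ closed.

For an active $\sigma\in A'$, consider the set of those extensions of $h$ to $A\cup A'$ which give equality in \eqref{neq}. It is a closed subset of the compact metrizable space $[0,1]^{A'}$, since $c_\sigma$ is summable. It has empty interior, since $y_{\sigma(0)}-c_\sigma(\sigma)v_{\sigma(0)}\ne0$, so that at most one value of $h(\sigma)$ gives equality when the other values are fixed. By Baire's theorem some extension avoids all these sets. This contradicts maximality and proves the Claim.

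Define a contraction $B$ by $Be_\sigma=h(\sigma)v_{\sigma(0)}$ for $\sigma\in\mathcal B$, and by $Be_s=0$ for finite sequences $s$. Suppose that $T$ commutes with $\Pi$, $B$ and all $R_n$, and is not a multiple of the identity. Pick $v$ in the unit ball with $Tv\notin\R v$. Choose $\sigma(0),\sigma(1),\dots$ recursively so that
$$
(v_{\sigma(0)},y_{\sigma(0)})=(v,Tv),\qquad y_{\sigma(n)}=Te_{\sigma|n}\quad(n\ge1).
$$
Then $Te_\sigma\in\ell_1(\mathcal B)$ and $R_nTe_\sigma=Te_{\sigma|n}=y_{\sigma(n)}$. So $\sigma$ is active and $c_\sigma=Te_\sigma$. The two sides of \eqref{neq} are now $TBe_\sigma$ and $BTe_\sigma$, a contradiction.
\end{proof}

\section{The Argyros--Haydon space -- basic facts}
Let $\X$ be the space denoted by $\X_K$ in \cite{AH}. We recall its structure from Sections 2--4 of that paper.

The construction depends on increasing sequences of integers $(m_j)$ and $(n_j)$ with $m_1\ge4$ and $n_j/m_j^2\to\infty$. It produces a countable set $\Gamma$, whose elements we call nodes, and a function $\rank:\Gamma\to\N$ with finite fibres. We put $\Gamma_t=\{\gamma:\rank\gamma\le t\}$ for $t\ge0$, so that $\Gamma_0=\emptyset$. Besides its unit vectors $(e^*_\gamma)$, the space $\ell_1(\Gamma)$ has a Schauder basis $(d^*_\gamma)$, ordered by rank. The space $\X$ is the closed span in $\ell_\infty(\Gamma)$ of the biorthogonal vectors $(d_\gamma)$.

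The vectors $d_\gamma^*$ with $\gamma\in\Gamma_t$ span $\ell_1(\Gamma_t)$. We denote by $P_t^*$ the basis projection onto this subspace, and by
$$
P_tw=\sum_{\gamma\in\Gamma_t}d^*_\gamma(w)d_\gamma,\qquad w\in\ell_\infty(\Gamma),
$$
its adjoint. Let $M=\sup_t\|P_t\|<\infty$.

Each node $\gamma$ has a weight $1/m_j$, and a functional $b^*_\gamma$ in the unit ball of $\ell_1(\Gamma_{\rank\gamma-1})$. It may also have a predecessor $\gamma^-$, of smaller rank and the same weight. We put $p(\gamma)=\rank\gamma^-$. If there is no predecessor, we put $p(\gamma)=0$ and read all terms involving $\gamma^-$ as zero. The defining relation of the construction is
\begin{equation}\label{BD}
e^*_\gamma=e^*_{\gamma^-}+\frac1{m_j}(I-P^*_{p(\gamma)})b^*_\gamma+d^*_\gamma .
\end{equation}
For the node of rank one $b_\gamma^*=0$, and the weight plays no role. A node without predecessor has age $1$; otherwise its age exceeds that of its predecessor by one.

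It follows from \eqref{BD} that $d_\gamma(\gamma)=1$, and that $d_\eta(\gamma)=0$ if $\eta\ne\gamma$ and $\rank\eta\ge\rank\gamma$. In particular $\|d_\gamma\|\ge1$, so $d^*_\gamma(x)\to0$ as $\rank\gamma\to\infty$, for every $x\in\X$.

\begin{fact}[\cite{AH}]\label{AH}\mbox{}
\begin{enumerate}
\item[(A1)] Let $j$ be even. There are infinitely many nodes $\gamma$ of weight $1/m_j$ without predecessor and with $b^*_\gamma=0$. Let $\xi$ have weight $1/m_j$, rank $p$ and age less than $n_j$, and let $b^*$ be a finitely supported element of the unit ball of $\ell_1(\Gamma\setminus\Gamma_p)$ with rational coordinates, possibly $0$. Then there are infinitely many nodes $\gamma$ with $\gamma^-=\xi$ and $b^*_\gamma=b^*$.
\item[(A2)] The natural pairing identifies $\X^*$ isomorphically with $\ell_1(\Gamma)$, and hence $\X^{**}$ with $\ell_\infty(\Gamma)$.
\item[(A3)] If an operator $S$ from $\X$ to a Banach space is not compact, then there is a u.w.n.\ sequence $(x_n)$ in $\X$ with $\|Sx_n\|\not\to0$.
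\item[(A4)] $\X$ has the scalar-plus-compact property.
\end{enumerate}
\end{fact}
Here (A1) is part of the definition of $\Gamma$ in \cite[Section 4]{AH}, (A2) is proved in \cite[Section 5]{AH}, and (A4) is the main theorem of \cite{AH}.

Statement (A3) combines two results of \cite[Section 5]{AH} on rapidly increasing sequences (RIS). First, any $n_j$ terms of an $L$-RIS have an average of norm at most $10L/m_j$, so every RIS is u.w.n. Second, an operator from $\X$ to any Banach space which maps every RIS to a norm null sequence does the same for every bounded block sequence. Such an operator $S$ satisfies $\|S(I-P_t)|_\X\|\to0$ and is compact.

By (A4) and Sobczyk's theorem, $\X$ does not contain $c_0$. We shall need two further properties of $\X$.

\begin{lemma}\label{lift}
Let $V$ be $\X$ or $C$, and let $S:V\to\ell_\infty(\Gamma)$ be compact modulo $\X$. Then $S$ is the sum of an operator with values in $\X$ and a compact operator.
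\end{lemma}
\begin{proof}
Let $Q:\ell_\infty(\Gamma)\to\ell_\infty(\Gamma)/\X$ be the quotient map. For every $w$ we have $\limsup_t\|(I-P_t)w\|\le(1+M)\|Qw\|$. If $L$ is a linear lifting of a finite-dimensional subspace of the quotient, then so is $(I-P_t)L$, and its norm is at most $2+M$ for large $t$.

The dual $V^*$ is isomorphic to an $L_1$-space, so it has the approximation property. Hence $QS=\sum_kS_k$ with operators $S_k$ of finite rank and $\sum_k\|S_k\|<\infty$ \cite[Theorem 1.e.5]{LT}. Lift each $S_k$ to a finite rank operator $\widetilde S_k$ of norm at most $(2+M)\|S_k\|$. Then $\sum_k\widetilde S_k$ is compact and $S-\sum_k\widetilde S_k$ takes values in $\X$.
\end{proof}

\begin{lemma}\label{CX}
Every operator $S:C\to\X$ is compact.
\end{lemma}
\begin{proof}
We regard $S^*$ as an operator from $\ell_1(\Gamma)$ to $C^*$. By Lemma~\ref{CK} it is weak$^*$-to-weak continuous, so $S^*d^*_\gamma\to0$ weakly as $\rank\gamma\to\infty$.

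Suppose that $S$ is not compact, so that $\inf_t\|(I-P_t)S\|>0$. Using the functionals $(I-P_t^*)e_\gamma^*/(1+M)$, we find $\delta>0$ such that for each $t$ there is a finitely supported $g\in\ell_1(\Gamma)$ with
\begin{equation}\label{g}
\|g\|_1\le1,\qquad P_t^*g=0,\qquad\|S^*g\|>\delta .
\end{equation}
Fix an even $j$. Let $V_a$ be the convex hull of the functionals $e^*_\xi$ with $\xi$ of weight $1/m_j$ and age $a$.

Let $\xi$ be such a node, with $a<n_j$ and rank $p\le t$, and let $g$ satisfy \eqref{g}. The restriction $b^*$ of $g$ to $\Gamma\setminus\Gamma_p$ has $(I-P_p^*)b^*=g$. Approximate $\pm b^*$ by functionals with rational coordinates, and apply (A1), \eqref{BD} and Mazur's theorem. This gives
\begin{equation}\label{step}
S^*(e^*_\xi\pm m_j^{-1}g)\in\overline{S^*V_{a+1}}\qquad\text{(norm closure)}.
\end{equation}

Fix $v\in V_1$. We choose $g_1,\dots,g_k$, for $k\le n_j-1$, so that $\|S^*g_r\|>\delta$ and, for each choice of signs $\epsilon\in\{-1,1\}^k$, there is $v_\epsilon\in V_{k+1}$ with
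$$
\Big\|S^*\Big(v+m_j^{-1}\sum_{r\le k}\epsilon_rg_r-v_\epsilon\Big)\Big\|<1 .
$$
For $k=0$ take $v_\emptyset=v$. For the inductive step, take $t$ larger than the ranks of all nodes occurring in the $v_\epsilon$, choose $g_{k+1}$ by \eqref{g}, and use \eqref{step} and convexity.

For $k=n_j-1$ we obtain $\|\sum_r\epsilon_rS^*g_r\|\le m_j(2\|S\|+1)$ for all signs. The $L_1$-space $C^*$ has cotype $2$ with constant $\sqrt2$, so
$$
\delta\sqrt{n_j-1}\le\sqrt2\,m_j(2\|S\|+1).
$$
This fails for large even $j$.
\end{proof}

\section{An extension of $\X$ and its functionals}
We now define the space $F$. Fix subspaces $K=K_0\subset K_1\subset\dots$ of $C$ with $\dim K_t/K<\infty$, whose union $K_\infty$ is dense in $C$. Put
$$
H_t=\{a\in C^*:\ \|a\|\le\tfrac12,\ a|_{K_t}=0\}.
$$
These sets are weak$^*$ compact and metrizable.

For even $j$, let $\Sigma_j$ be the set of nodes $\gamma$ of weight $1/m_j$ without predecessor and with $b_\gamma^*=0$. For a node $\xi$ of weight $1/m_j$, with $j$ even, and of age less than $n_j$, let $\Sigma(\xi)$ be the set of nodes $\gamma$ with $\gamma^-=\xi$ and $b^*_\gamma=0$. These sets are pairwise disjoint, and they are infinite by (A1). We call their elements \emph{free} nodes. To each free node $\gamma$ assign a functional $a_\gamma\in H_{p(\gamma)}$ in such a way that
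\begin{enumerate}
\item[($*$)] every element of $H_0$ is a weak$^*$ cluster point of $(a_\gamma)_{\gamma\in\Sigma_j}$, and every element of $H_{\rank\xi}$ is a weak$^*$ cluster point of $(a_\gamma)_{\gamma\in\Sigma(\xi)}$,
\end{enumerate}
for all $j$ and $\xi$ as above.

Given functionals $a_\eta\in C^*$ for all nodes $\eta$, we define for $t\ge0$ and $f\in C$ a function on $\Gamma$ by
$$
\Omega_tf=\sum_{\rank\eta>t}a_\eta(f)d_\eta .
$$
The sum is finite at each node, and $\Omega_tf$ vanishes on $\Gamma_t$.

\begin{lemma}\label{omega}
The functionals $a_\gamma$ at the remaining nodes can be chosen so that $\|\Omega_tf\|_\infty\le\|f\|$ for all $t\ge0$ and $f\in K_t$, and $\Omega_0f=0$ for $f\in K$.
\end{lemma}
\begin{proof}
By induction on the rank of $\gamma$ we arrange that $\|a_\gamma\|\le\frac12$, that $a_\gamma|_K=0$, and that $|\Omega_tf(\gamma)|\le\|f\|$ whenever $t\ge0$ and $f\in K_t$.

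Let $\gamma$ have weight $1/m_j$ and let $p=p(\gamma)$. The formula
\begin{equation}\label{cancel}
a_\gamma(f)=-m_j^{-1}b^*_\gamma(\Omega_pf),\qquad f\in K_p,
\end{equation}
involves on the right only nodes of smaller rank. By the inductive hypothesis it defines a functional on $K_p$ of norm at most $\frac14$ which vanishes on $K$. If $\gamma$ is not free, extend it to $C$ by the Hahn--Banach theorem. If $\gamma$ is free, the functional already assigned satisfies \eqref{cancel}, both sides being zero.

Let $f\in K_t$ and $\rank\gamma>t$. By \eqref{BD},
$$
\Omega_tf(\gamma)=\Omega_tf(\gamma^-)+m_j^{-1}b^*_\gamma(\Omega_{\max(p,t)}f)+a_\gamma(f).
$$
If $p\ge t$, the last two terms cancel by \eqref{cancel}, and the first is bounded by $\|f\|$. If $p<t$, the first term is zero, and the other two are bounded by $\frac14\|f\|$ and $\frac12\|f\|$.
\end{proof}

For $f\in K_t$ we have $\Omega_0f-\Omega_tf\in\X$. So $\Omega_0$ maps $K_\infty$ linearly into $\ell_\infty(\Gamma)$, and
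\begin{equation}\label{distX}
\dist(\Omega_0f,\X)\le\|f\|,\qquad f\in K_\infty .
\end{equation}

\begin{definition}
The space $F$ is the closure in $\ell_\infty(\Gamma)\oplus_\infty C$ of
$$
\{(x+\Omega_0f,f):\ x\in\X,\ f\in K_\infty\}.
$$
We denote by $q:F\to C$ the second coordinate map. For $\xi\in\Gamma$ we define $\phi_\xi\in B_{F^*}$ by $\phi_\xi(w,f)=w(\xi)$.
\end{definition}
The space $F$ is separable. We identify $x\in\X$ with $(x,0)\in F$, and $k\in K$ with $(0,k)\in F$. Thus $\|x+k\|=\max(\|x\|,\|k\|)$, the map $q$ is isometric on $K$, and each $\phi_\xi$ vanishes on $K$.

By \eqref{distX} the kernel of $q$ is $\X$. For $f\in K_t$ the element $(\Omega_tf,f)$ lies in $F$ and has norm $\|f\|$. Hence $q$ identifies $F/\X$ isometrically with $C$.

The next lemma says that the functionals $\phi_\xi$ can absorb many functionals coming from $C$ without leaving the unit ball of $F^*$.

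\begin{lemma}\label{tree}
For every $N$ there are sets $\{0\}=D_0\subset D_1\subset\dots\subset D_N\subset B_{F^*}$ of functionals vanishing on $K$, and integers $t(\psi)\ge0$ for $\psi\in D_N$, with $t(0)=0$, such that
$$
\psi+a\circ q\in\overline{D_{k+1}}^{\,w^*}\qquad\text{whenever }k<N,\ \psi\in D_k,\ a\in H_{t(\psi)} .
$$
\end{lemma}
\begin{proof}
Choose an even $j$ with $n_j\ge N$. Let $D_k$ consist of $0$ and the functionals $\phi_\xi$ with $\xi$ of weight $1/m_j$ and age at most $k$. Put $t(\phi_\xi)=\rank\xi$.

For a free node $\gamma$, relation \eqref{BD} reads $e^*_\gamma=e^*_{\gamma^-}+d^*_\gamma$. Therefore
$$
(\phi_\gamma-\phi_{\gamma^-}-a_\gamma\circ q)(x+\Omega_0f,f)=d^*_\gamma(x),\qquad x\in\X,\ f\in K_\infty .
$$
The functionals $\phi_\gamma-\phi_{\gamma^-}-a_\gamma\circ q$ are uniformly bounded, so they tend weak$^*$ to zero as $\rank\gamma\to\infty$. Now apply ($*$), to $\Sigma_j$ if $\psi=0$ and to $\Sigma(\xi)$ if $\psi=\phi_\xi$.
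\end{proof}

\section{Glued sums and their operators}
In this section $\Lambda$ is a non-empty set and $E$ is a Banach space with property (S), possibly $E=\{0\}$. Put
$$
\bF=E\oplus_1\ell_1(\Lambda,F),\quad \bY=E\oplus_1\ell_1(\Lambda,\X),\quad \bK=\ell_1(\Lambda,K),\quad \bC=\ell_1(\Lambda,C).
$$
Both $\bY$ and $\bK$ are subspaces of $\bF$. We write $q:\bF\to\bC$ for the map which is zero on $E$ and acts as $q$ in each other coordinate. It is isometric on $\bK$, and it identifies $\bF/\bY$ isometrically with $\bC$.

\begin{definition}\label{glue}
Let $U:\bK\to\bF$ be any operator with $\|U\|\le\frac1{50}$. The \emph{glued sum} determined by $U$ is
$$
W=\bF/\{k-Uk:\ k\in\bK\}.
$$
We denote by $\rho:\bF\to W$ the quotient map and put $Y=\rho(\bY)$. For $c\in\ell_1(\Lambda)$ we define $\iota_c:F\to W$ by $\iota_cz=\rho(c\otimes z)$.
\end{definition}
The subspace divided out is closed because $\|U\|<1$. For $y\in\bY$ and $k\in\bK$ we have $\|y+k\|\ge\max(\|y\|,\|k\|)$, and so
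\begin{equation}\label{iso}
\|\rho y\|\ge\tfrac{49}{50}\|y\|,\qquad y\in\bY .
\end{equation}
In particular $Y$ is closed. For $y\in E$ we have $\|y+k\|=\|y\|+\|k\|$, so $\rho$ is isometric on $E$. For $w\in W$,
\begin{equation}\label{distY}
\dist(w,Y)=\inf\{\|qz\|:\ z\in\bF,\ \rho z=w\}.
\end{equation}
For each $\beta\in\Lambda$, the map $\rho y\mapsto y(\beta)$ from $Y$ to $\X$ extends, by injectivity of $\ell_\infty(\Gamma)$, to an operator
$$
\pi_\beta:W\to\ell_\infty(\Gamma).
$$

\begin{lemma}\label{correct}
For every $\psi\in B_{\bF^*}$ vanishing on $\bK$ there is $\widetilde\psi\in W^*$ with $\|\widetilde\psi\|\le2$ and
$$
|\widetilde\psi(\rho z)-\psi(z)|\le\tfrac1{49}\|qz\|,\qquad z\in\bF .
$$
\end{lemma}
\begin{proof}
Since $q$ is isometric on $\bK$, the Hahn--Banach theorem gives successively $\chi_n\in\bC^*$ with $\|\chi_n\|\le50^{-n}$ and
$$
\chi_1(qk)=\psi(Uk),\qquad\chi_{n+1}(qk)=\chi_n(qUk),\qquad k\in\bK .
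$$
The sum $\chi=\sum_n\chi_n$ has norm at most $\frac1{49}$ and satisfies $\chi(qk)=\psi(Uk)+\chi(qUk)$. Thus $\psi+\chi\circ q$ vanishes on all vectors $k-Uk$, and it defines the required functional.
\end{proof}

The following proposition is our main estimate.

\begin{proposition}\label{key}
If $(w_n)$ is a u.w.n.\ sequence in $W$, then $\dist(w_n,Y)\to0$.
\end{proposition}
\begin{proof}
Suppose not. After passing to a subsequence and rescaling, we have $1<\dist(w_n,Y)<2$ for all $n$. By \eqref{distY} choose $z_n\in\bF$ with $\rho z_n=w_n$ and $\|qz_n\|<2$.

\begin{claim}
If $H\subset\bC$ is finite-dimensional, then $\dist(qz_n,H+q\bK)\ge\frac13$ for all large $n$.
\end{claim}
Otherwise, by compactness of bounded sets in the image of $H$ in $\bC/q\bK$, there is an infinite set $J\subset\N$ with $\dist(qz_n-qz_m,q\bK)<\frac34$ for all $n,m\in J$. Given $n,m\in J$, choose $k\in\bK$ with $\|q(z_n-z_m-k)\|<\frac34$. Then $\|k\|<5$. Since $w_n-w_m=\rho(z_n-z_m-k+Uk)$, formula \eqref{distY} gives
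$$
\dist(w_n-w_m,Y)<\tfrac34+\tfrac5{50}<1 .
$$
Let $m\to\infty$ in $J$. As $(w_m)$ is weakly null, we get $\dist(w_n,Y)\le1$. This contradiction proves the Claim.

Fix $N$ and take the sets $D_k$ of Lemma~\ref{tree}. Let $\bD_k\subset B_{\bF^*}$ consist of the functionals which vanish on $E$ and are given by a finitely supported family $(\psi_\beta)_{\beta\in\Lambda}$ of elements of $D_k$. They all vanish on $\bK$. We choose $l_1<\dots<l_N$ and $\psi^r\in\bD_r$, starting from $\psi^0=0$, so that
\begin{equation}\label{ind}
\psi^r(z_{l_s})>\tfrac18\qquad(1\le s\le r).
\end{equation}

Suppose that $\psi=\psi^{r-1}=(\psi_\beta)$ has been chosen. Only finitely many of the integers $t(\psi_\beta)$ are non-zero. So there is a finite-dimensional subspace $H\subset\bC$ such that $H+q\bK$ contains $qz_{l_s}$ for all $s<r$, and contains $e_\beta\otimes f$ for all $\beta\in\Lambda$ and $f\in K_{t(\psi_\beta)}$. By Lemma~\ref{correct},
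$$
|\psi(z_n)|\le|\widetilde\psi(w_n)|+\tfrac2{49}<\tfrac1{24}
$$
for all large $n$. Choose $l_r$ larger than the earlier indices, so that this inequality and the Claim hold for $n=l_r$. By the Hahn--Banach theorem there is $a=(a_\beta)\in\bC^*$ which vanishes on $H+q\bK$ and satisfies $\|a\|\le\frac12$ and $a(qz_{l_r})\ge\frac16$.

The functional $\psi+a\circ q$ agrees with $\psi$ at $z_{l_s}$ for $s<r$. At $z_{l_r}$ it exceeds $\frac16-\frac1{24}=\frac18$. Moreover $a_\beta\in H_{t(\psi_\beta)}$ for every $\beta$, so each coordinate $\psi_\beta+a_\beta\circ q$ lies in the weak$^*$ closure of $D_r$. On bounded subsets of $\bF^*$, weak$^*$ convergence is coordinatewise weak$^*$ convergence. Hence $\psi+a\circ q$ lies in the weak$^*$ closure of $\bD_r$, and we can choose $\psi^r\in\bD_r$ satisfying \eqref{ind}.

Finally, apply Lemma~\ref{correct} to $\psi^N$. We obtain a functional on $W$ of norm at most $2$ which exceeds $\frac18-\frac1{24}=\frac1{12}$ at each $w_{l_s}$. Therefore $\|\sum_{s\le N}w_{l_s}\|\ge N/24$. As $N$ was arbitrary, $(w_n)$ is not u.w.n.
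\end{proof}

\begin{corollary}\label{null}
If $(w_n)$ is u.w.n.\ in $W$ and $\|\pi_\beta w_n\|\to0$ for every $\beta\in\Lambda$, then $\|w_n\|\to0$. Moreover, $W$ does not contain $c_0$.
\end{corollary}
\begin{proof}
By Proposition~\ref{key} there are $y_n\in\bY$ with $\|w_n-\rho y_n\|\to0$. By \eqref{iso} the sequence $(y_n)$ is u.w.n. Its component in $E$ tends to zero by property (S). Its component in $\ell_1(\Lambda,\X)$ is weakly null, and each of its coordinates tends to zero in norm. If this component were not norm null, a gliding hump argument would give a subsequence equivalent to the basis of $\ell_1$, which is impossible. This proves the first statement.

Suppose that $(w_n)$ is equivalent to the basis of $c_0$. It is then u.w.n., so there is $\beta$ with $\|\pi_\beta w_n\|\not\to0$, while $\dist(\pi_\beta w_n,\X)\to0$. A summable perturbation of a subsequence of $(\pi_\beta w_n)$ gives a weakly unconditionally Cauchy series in $\X$ whose terms do not tend to zero. By the Bessaga--Pe\l czy\'nski theorem $\X$ contains $c_0$, a contradiction.
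\end{proof}

\begin{proposition}\label{ops}\mbox{}
\begin{enumerate}
\item Every operator from $C$ to $W$ is compact.
\item For every operator $S:F\to W$ there is a unique $c\in\ell_1(\Lambda)$ such that $S-\iota_c$ is compact. Moreover $\|c\|\le L\|S\|$, where $L$ is an absolute constant.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V$ be $\X$ or $C$, and let $S:V\to W$ be an operator. We first observe the following.
\begin{enumerate}
\item[($\dagger$)] If $R$ is an operator from $W$ to a Banach space and $RS$ is not compact, then there is a bounded sequence $(v_n)$ in $V$ such that $(Sv_n)$ is u.w.n.\ and $\|RSv_n\|\not\to0$.
\end{enumerate}
For $V=\X$ this follows from (A3). For $V=C$, take a bounded sequence whose image under $RS$ is separated, and apply Lemma~\ref{CK} and Corollary~\ref{null}.

Take for $R$ the quotient map onto $W/Y$. Then ($\dagger$) and Proposition~\ref{key} show that $S$ is compact modulo $Y$. Since $\pi_\beta(Y)\subset\X$, each $\pi_\beta S$ is compact modulo $\X$. By Lemma~\ref{lift},
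\begin{equation}\label{coord}
\pi_\beta S=S_\beta+(\text{compact operator}),\qquad S_\beta:V\to\X .
\end{equation}
We also observe:
\begin{enumerate}
\item[($\ddagger$)] If all the operators $\pi_\beta S$ are compact, then $S$ is compact.
\end{enumerate}
Indeed, let $(v_n)$ be bounded with $(Sv_n)$ u.w.n. Each sequence $(\pi_\beta Sv_n)_n$ is weakly null and relatively compact, hence norm null. Corollary~\ref{null} gives $\|Sv_n\|\to0$, and we apply ($\dagger$) with $R=I$.

Statement (1) now follows from \eqref{coord}, Lemma~\ref{CX} and ($\ddagger$).

For (2), apply \eqref{coord} to $S|_\X$. By (A4) there are scalars $c(\beta)$ such that $\pi_\beta S|_\X-c(\beta)I$ is compact, where $I$ is the inclusion of $\X$ in $\ell_\infty(\Gamma)$. By (A3), applied to the identity, we can fix a u.w.n.\ sequence $(x_n)$ in $\X$ with $1\le\|x_n\|\le2$. Proposition~\ref{key} gives $y_n\in\bY$ with $\|Sx_n-\rho y_n\|\to0$. Then $\|y_n(\beta)-c(\beta)x_n\|\to0$ for each $\beta$. By Fatou's lemma and \eqref{iso},
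$$
\sum_\beta|c(\beta)|\le\liminf_n\|y_n\|\le3\|S\| .
$$

Put $S'=S-\iota_c$. Since $\pi_\beta\iota_c|_\X=c(\beta)I$, the restriction $S'|_\X$ is compact by ($\ddagger$). By (A2), its second adjoint is a compact operator from $\ell_\infty(\Gamma)$ to $W$ which extends $S'|_\X$. Composing it with the first coordinate map of $F$, we get a compact operator $S'':F\to W$ which agrees with $S'$ on $\X$. The difference $S'-S''$ factors through $F/\X=C$, so it is compact by (1). Hence $S'$ is compact.

Uniqueness follows from \eqref{iso}, which gives $\|\iota_cx\|\ge\frac{49}{50}\|c\|\,\|x\|$ for $x\in\X$.
\end{proof}

\section{Construction of the spaces}
It remains to choose the operator $U$.

\begin{theorem}\label{main}
Let $\kappa$ be an infinite cardinal with the covering property; for example, let $\kappa=\aleph_n$ or $\kappa^{\aleph_0}=\kappa$. Let $E$ be a Banach space with property (S) and of density at most $\kappa$. There is a family $(W_s)_{s\subset\kappa}$ of Banach spaces of density $\kappa$, each containing $E$ isometrically, such that
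\begin{enumerate}
\item every operator on $W_s$ is a scalar multiple of the identity plus a compact operator;
\item for $s\ne t$, every operator from $W_s$ to $W_t$ is compact.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the notation of Section 5 with $\Lambda=\kappa$, and fix the following objects.
\begin{itemize}
\item Contractions $(A_i)_{i\ge2}$ on $\ell_1(\Lambda)$ as in Proposition~\ref{rigid}. For $s\subset\Lambda$, we let $A^s_1$ be the coordinate projection onto $\ell_1(s)$, and put $A_i^s=A_i$ for $i\ge2$.
\item A sequence $(x_n)$ in the unit ball of $\X$ without convergent subsequence.
\item A dense subset $Z$ of the unit ball of $\bF$, of cardinality $\kappa$.
\item Countable sets $Z_\beta=\{z_{\beta,n}:n\in\N\}\subset Z$, for $\beta\in\Lambda$, such that every countable subset of $Z$ is contained in one of them. They exist by the covering property.
\end{itemize}
Enumerate the coordinate functions spanning $K$ as $r_{i,n}$, where $i\ge0$ and $n\ge1$. The vectors $e_\beta\otimes r_{i,n}$ form an isometric $\ell_1$-basis of $\bK$. So the formulas
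$$
U_s(e_\beta\otimes r_{0,n})=\tfrac1{50}\,z_{\beta,n},\qquad
U_s(e_\beta\otimes r_{i,n})=\tfrac1{50}\,(A^s_ie_\beta)\otimes x_n\quad(i\ge1)
$$
define an operator $U_s:\bK\to\bF$ of norm at most $\frac1{50}$.

Let $W_s$ be the glued sum determined by $U_s$, with the associated maps $\rho_s$ and $\iota^s_c$. It is a quotient of $\bF$ and contains a copy of $\ell_1(\Lambda,\X)$, so it has density $\kappa$. It contains $E$ isometrically. Since $\rho_sk=\rho_sU_sk$ for $k\in\bK$, we have
\begin{align}
\iota^s_{e_\beta}r_{0,n}&=\tfrac1{50}\,\rho_sz_{\beta,n}&&(\beta\in\Lambda),\label{rel0}\\
\iota^s_cr_{i,n}&=\tfrac1{50}\,\iota^s_{A^s_ic}x_n&&(c\in\ell_1(\Lambda),\ i\ge1).\label{rel1}
\end{align}

Let $T:W_s\to W_t$ be an operator, where possibly $s=t$. By Proposition~\ref{ops}, for each $c\in\ell_1(\Lambda)$ there is a unique $\widehat Tc\in\ell_1(\Lambda)$ such that $T\iota^s_c-\iota^t_{\widehat Tc}$ is compact. By uniqueness and the norm estimate in that proposition, $\widehat T$ is an operator on $\ell_1(\Lambda)$.

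Fix $i\ge1$ and $c\in\ell_1(\Lambda)$. Write $\equiv$ between two sequences, indexed by $n$, whose difference is relatively compact. Using \eqref{rel1} in $W_t$ and in $W_s$, we obtain
$$
\iota^t_{A^t_i\widehat Tc}\,x_n=50\,\iota^t_{\widehat Tc}\,r_{i,n}\equiv50\,T\iota^s_c\,r_{i,n}=T\iota^s_{A^s_ic}\,x_n\equiv\iota^t_{\widehat TA^s_ic}\,x_n .
$$
For $d\ne0$, the map $\iota^t_d$ is an isomorphism on $\X$, so $(\iota^t_dx_n)_n$ is not relatively compact. Consequently
$$
A_i^t\widehat T=\widehat TA_i^s\qquad(i\ge1).
$$
The relations with $i\ge2$ give $\widehat T=\lambda I$ for some scalar $\lambda$. If $s\ne t$, the relation with $i=1$ gives $\lambda=0$.

Put $T'=T-\lambda I$ if $s=t$, and $T'=T$ otherwise. Then $T'\iota^s_{e_\beta}$ is compact for every $\beta\in\Lambda$. By \eqref{rel0}, each set $T'\rho_s(Z_\beta)$ is relatively compact. Every sequence in $Z$ lies in some $Z_\beta$, so $T'\rho_s(Z)$ is relatively compact. Since $Z$ is dense in the unit ball of $\bF$ and $\rho_s$ is a quotient map, $T'$ is compact.
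\end{proof}

\begin{corollary}
For every cardinal $\lambda$ there is a Banach space of density greater than $\lambda$ with the scalar-plus-compact property. Such a space, if infinite-dimensional, is indecomposable and is isomorphic to none of its proper subspaces or proper quotients.
\end{corollary}
\begin{proof}
We may assume that $\lambda$ is infinite. Apply Theorem~\ref{main} with $\kappa=2^\lambda$. Every operator on the space is compact or Fredholm of index zero, which gives the remaining assertions.
\end{proof}

\begin{remark}
Theorem~\ref{main} also gives complex examples. An operator between the complexifications of $W_s$ and $W_t$ has the form $T_1+iT_2$ with real operators $T_1,T_2$, so (1) and (2) persist.
\end{remark}

\begin{remark}
Under the generalized continuum hypothesis, Theorem~\ref{main} covers every cardinal of uncountable cofinality. It does not cover uncountable cardinals of countable cofinality, which never have the covering property. Also, the spaces $W_s$ contain $\ell_1(\kappa)$, so they are far from being HI. This leaves two questions.

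Is every infinite cardinal, in particular $\aleph_\omega$, the density of a space with the scalar-plus-compact property? Is there a non-separable HI space with this property?
\end{remark}

\end{document}
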